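# Symplectic four-manifolds on and near the Bogomolov–Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge1$ we construct infinitely many closed aspherical symplectic four-manifolds with $c_1^2=9\chi_h=9n$ that are not homotopy equivalent to any complex surface. Thus Yau's characterization of equality in the Bogomolov–Miyaoka–Yau inequality fails for symplectic manifolds. We also construct infinitely many simply connected minimal complex surfaces on the line $K^2=9\chi-22$. Using these surfaces, we realize every pair with $0\le c_1^2\le 9\chi_h-28$ by a simply connected minimal symplectic four-manifold.

## 1. Introduction

For a closed oriented four-manifold with Euler number $e$ and signature $\sigma$, put
$$\chi=\frac{e+\sigma}{4},\qquad c_1^2=2e+3\sigma,\qquad \delta=9\chi-c_1^2=\chi-\sigma .$$
A minimal surface of general type satisfies the Bogomolov–Miyaoka–Yau (BMY) inequality $\delta\ge0$. By Yau and Miyaoka, equality holds only for quotients of the complex ball. The inequality is conjectured for all symplectic four-manifolds other than blow-ups of irrational ruled surfaces, and it is open even in the simply connected case [Li2, FHP].

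The geography problem asks which pairs $(\chi,c_1^2)$ occur for minimal symplectic manifolds, with or without a prescribed fundamental group. The difficult region is that of positive signature, $8\chi<c_1^2\le9\chi$.

### Previous results

*On the BMY line.* Ball quotients exist for every $\chi\ge1$, as covers of the Cartwright–Steger surface [CS]. The construction of non-Kähler symplectic manifolds on the line is posed as an open problem in T.-J. Li's survey [Li2, §4]. I know of no earlier example with $\chi>0$.

*Negative and small signature.* Every pair with $0\le c_1^2\le8\chi-1$ is realized by a simply connected minimal symplectic manifold [ABBKP, AP]. Baykur [Ba] recently realized signature zero for all $\chi\ge2$. Small positive signatures are treated in [AHP, AS, ASY]. Akhmedov, Park, Sakallı and Yeung [APSY], whose paper was the starting point for this one, realize $(\chi,c_1^2)=(11,89)$ with every finite cyclic fundamental group.

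*Near the BMY line.* Symplectic families with $c_1^2/\chi\to9$ were found by Stipsicz [St] and Niepel [Ni] in the simply connected case, and by Baldridge and Kirk [BK] for any fundamental group. See [FHP] for spin manifolds. Roulleau and Urzúa [RU] proved that the slopes $c_1^2/c_2$ of simply connected surfaces of general type are dense in $[2,3]$. These results control the ratio $\delta/\chi$ but do not bound $\delta$. Rito and Roulleau [RR] constructed a tower of surfaces with $\delta=18$. They checked by computer that its first few members are simply connected and conjectured that all are.

### New results

**Theorem A.** *For every $n\ge1$ there are infinitely many closed aspherical symplectic four-manifolds with $\chi=n$ and $c_1^2=9n$ whose first Betti numbers are odd and pairwise distinct. None is homotopy equivalent to a compact complex surface.*

*Moreover, every pair of integers $(\chi,c)$ with $0\le c\le9\chi$ is realized as $(\chi,c_1^2)$ by a minimal symplectic four-manifold.*

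The first statement solves the problem in [Li2]. The second fills the whole region allowed by the conjectured inequality.

**Theorem B.** *There is a simply connected minimal complex surface of general type with invariants $(\chi,K^2)$ in each of the following cases:*

1. *$\chi\ge9$ is odd and $K^2=9\chi-22$;*
2. *$\chi\ge10$ is even and $K^2=9\chi-24$;*
3. *$8\chi\le K^2\le9\chi-94$ and $K^2+\chi\equiv0\pmod4$.*

So for every $\chi\ge9$, the largest $K^2$ of a simply connected surface lies between $9\chi-24$ and $9\chi-1$. By (3), every rational number in $[2,3)$ is the Chern slope of a simply connected minimal surface.

**Theorem C.** *Let $\chi,c$ be integers with $8\chi\le c\le9\chi-28$.*

1. *There are infinitely many pairwise nondiffeomorphic minimal symplectic manifolds homeomorphic to $(2\chi-1)\mathbb{CP}^2\#(10\chi-c-1)\overline{\mathbb{CP}}{}^2$.*
2. *For every $m\ge2$, the pair $(\chi,c)$ is realized by a minimal symplectic manifold with fundamental group $\mathbb Z/m$.*
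3. *For every finitely presented group $G$ there is a constant $C_G$ such that, if also $c\le9\chi-C_G$, the pair is realized by a minimal symplectic manifold with fundamental group $G$.*

Together with [ABBKP, AP], this realizes every pair with $0\le c\le9\chi-28$ by a simply connected minimal symplectic manifold. If the symplectic BMY conjecture holds, this settles the simply connected geography problem up to an additive constant.

### Scope

We do not prove or disprove the BMY conjecture, and we do not settle the conjecture of [RR]. Theorem C does not cover $0\le\delta\le27$, where the small examples cited above lie.

Theorem A uses no computer calculation. Theorems B and C use known computer-assisted facts about the Cartwright–Steger surface, listed in §4.1, and no new computation.

The recent preprint [BSS] also studies Lefschetz fibrations on the BMY line. I have not been able to consult its text, so the comparisons above do not take it into account.

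## 2. Standard tools

**(S1) Symplectic sums** [Go]. Let $F_i\subset M_i$, $i=1,2$, be connected symplectic surfaces of the same genus $g$ and opposite squares. After rescaling one form, the sum $M_1\#_{F_1=F_2}M_2$ is symplectic, for any isotopy class of orientation-preserving identifications $F_1\cong F_2$. Its invariants are
$$\sigma=\sigma(M_1)+\sigma(M_2),\qquad \delta=\delta(M_1)+\delta(M_2)+g-1 .$$
Also, a Lagrangian torus that is nonzero in real homology becomes symplectic after a small perturbation of the form.

**(S2) Minimality** [Us]. Such a sum is minimal if $g\ge1$, neither $M_i\setminus F_i$ contains a symplectic $(-1)$-sphere, and neither $M_i$ is an $S^2$-bundle. Minimality depends only on the oriented smooth manifold [Li1].

**(S3) Orbit spaces** [Ar]. Suppose a group acts properly discontinuously on a simply connected manifold. The fundamental group of the orbit space is the quotient of the group by the subgroup generated by the elements that have fixed points.

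## 3. Non-Kähler manifolds on the BMY line

We remove all the singular fibres from an elliptic surface and glue in cusped ball quotients along their cusps. The torus fibres then lie in the cusps as Lagrangian tori. A relation in first homology lets us make them symplectic.

### 3.1. The boundary manifolds

Call a circle bundle $\pi:N\to T^2$ with oriented total space a *unit bundle* if it is the oriented boundary of the disc bundle of Euler number $+1$.

**Lemma 3.1.** *For a unit bundle, $\pi_*$ is an isomorphism on $H_1(\,\cdot\,;\mathbb Z)$ and $\pi^*$ is zero on $H^2(\,\cdot\,;\mathbb R)$. Given two unit bundles and a primitive class in $H_1$ of each, some orientation-preserving bundle isomorphism carries one class to the other.*

*Proof.* The first statement follows from the Gysin sequence. For the second, $SL_2(\mathbb Z)$ acts transitively on primitive vectors. An orientation-preserving diffeomorphism of the bases lifts to the bundles because their Euler numbers agree. ∎

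### 3.2. The hyperbolic piece

Let $\zeta=e^{\pi i/3}$ and $A=(\mathbb C/\mathbb Z[\zeta])^2$, with coordinates $(z,w)$. Since $\zeta$ and $1-\zeta$ are units, the elliptic curves
$$w=0,\qquad z=0,\qquad w=z,\qquad w=\zeta z$$
meet only at the origin, and they do so pairwise transversely. Let $\hat A$ be the blow-up at the origin. The proper transforms $T_1,\dots,T_4$ are disjoint tori of square $-1$.

This is Hirzebruch's example [Hi]. The complement $\hat A\setminus\bigcup T_i$ is a finite-volume ball quotient, with one cusp for each $T_i$ [Ho].

Let $U$ be the complement of small open tubular neighbourhoods of the $T_i$. It is aspherical, and its four boundary components $N_i$ are $\pi_1$-injective. Oriented as the boundary of $U$, they are unit bundles. By additivity,
$$e(U)=1,\qquad \sigma(U)=-1+4=3. \tag{3.1}$$

**Lemma 3.2.** *There are primitive classes $\gamma_i\in H_1(N_i;\mathbb Z)$ and a class in $H^2(U;\mathbb R)$ whose restriction to each $N_i$ is Poincaré dual to $\gamma_i$.*

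*Proof.* Identify $H_1(N_i)$ with $H_1(T_i)\subset H_1(\hat A)=\mathbb Z[\zeta]^2$, and take
$$\gamma_1=(-\zeta,0),\quad \gamma_2=(0,1-2\zeta),\quad \gamma_3=(\zeta^2,\zeta^2),\quad \gamma_4=(1,\zeta).$$
Each is primitive over $\mathbb Z$. Their sum is zero because $\zeta^2-\zeta+1=0$.

The kernel of $H_1(U)\to H_1(\hat A)$ is generated by the meridians of the $T_i$, and these already vanish in $H_1(N_i)$. Hence $\sum\gamma_i=0$ in $H_1(U)$. So $(\gamma_1,\dots,\gamma_4)$ is the boundary of a class in $H_2(U,\partial U)$. Up to an overall sign, its Lefschetz dual is the required class. ∎

### 3.3. The elliptic piece

Let $p:E(n)\to S^2$ be an elliptic surface with a section whose singular fibres are $12n$ rational curves with one node. It has $e=12n$ and $\sigma=-8n$. Let $\xi$ be a Kähler form for which the fibres have area $1$.

Let $P_1,\dots,P_{12n}$ be the preimages of small disjoint discs about the critical values, and put $V=E(n)\setminus\bigcup\operatorname{int}P_j$. Then $V$ is a torus bundle over a sphere with $12n$ holes. It is aspherical, with $\pi_1$-injective boundary components. Since $e(P_j)=1$ and $\sigma(P_j)=0$,
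$$e(V)=0,\qquad\sigma(V)=-8n. \tag{3.2}$$

**Lemma 3.3.** *The oriented boundary $\partial P_j$ is a unit bundle, in such a way that each fibre of $p$ is the preimage of a circle in the base torus. The class $[\xi]|_{\partial P_j}$ is Poincaré dual to a primitive integral class.*

*Proof.* The manifold $\partial P_j$ is the mapping torus of a linear Dehn twist of $T^2$. Translation in the direction of the vanishing cycle is a free circle action that preserves the fibres of $p$. Its quotient is a torus.

To find the Euler number, fibre $T^3$ by circles parallel to the vanishing cycle. Then $\partial P_j$ is the result of $(-1)$-surgery on one of these circles [GS, §8.2]. This is the boundary of the plumbing of a torus of square $0$ with a sphere of square $-1$. Blowing down the sphere leaves a torus of square $+1$.

The group $H_2(P_j;\mathbb Z)$ is generated by a fibre, so $[\xi]|_{P_j}$ is integral. Its restriction to $\partial P_j$ takes the value $1$ on a fibre, and so is primitive. ∎

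### 3.4. The gluing

Let $\mathcal U$ be the disjoint union of $3n$ copies of $U$. Match its $12n$ boundary components with the $\partial P_j$ in any way. By Lemmas 3.1 and 3.3, we may identify matched components by orientation-preserving bundle isomorphisms that send each $\gamma_i$ to the dual of $[\xi]|_{\partial P_j}$. Put
$$Z_n=\mathcal U\cup V .$$
This is a closed connected oriented manifold. By (3.1), (3.2) and Novikov additivity,
$$e(Z_n)=3n,\qquad \sigma(Z_n)=9n-8n=n .$$
Thus $\chi=n$ and $c_1^2=9n$. The manifold $Z_n$ is aspherical, because it is a union of aspherical pieces along aspherical $\pi_1$-injective boundaries.

**Proposition 3.4.** *$Z_n$ has a symplectic form for which the fibres of $p$ outside a collar of $\partial V$ are symplectic.*

*Proof.* Let $\omega$ be a Kähler form on $\hat A$. Take the tubular neighbourhoods of the $T_i$ to be standard symplectic ones. On them
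$$\omega=\pi^*(\omega|_{T_i})+d(r^2\theta),$$
where $r$ is a radial coordinate and $\theta$ is a connection form. The restriction of $\omega$ to a level set of $r$ is therefore pulled back from $T_i$.

Enlarge $\mathcal U$ to $\mathcal U^+=\mathcal U\cup O$, where $O=\partial\mathcal U\times[0,1]$ is a union of level sets of $r$. Write $s$ for the collar coordinate, with $s=0$ on $\partial\mathcal U$. Identify $O$ with a collar of $\partial V$ in $V$ on which $p$ is a product. This embeds $\mathcal U^+$ in $Z_n$, preserving orientation. Put $V_a=V\setminus\{s<a\}$.

*The first closed form.* Each fibre of $p$ in $O$ lies in a level set of $r$ and projects to a circle in some $T_i$. So $\omega$ vanishes on it. By Lemma 3.1, $\omega=d\lambda$ on $O$. Choose a function $\rho(s)$ equal to $1$ for $s\le\frac12$ and to $0$ near $s=1$. Define $\omega_0$ to be $\omega$ on $\mathcal U$, $d(\rho\lambda)$ on $O$, and zero elsewhere. This closed form equals $\omega$ outside $V_{1/2}$. It vanishes on every fibre of $p|_V$, because $\rho$ is constant on fibres.

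*The second closed form.* By Lemma 3.2 and the choice of gluing, there is a closed form $\eta'$ on $\mathcal U^+$ with $\xi-\eta'=d\mu$ on $O$. Choose $\rho'(s)$ equal to $0$ near $s=0$ and to $1$ for $s\ge\frac14$. Then $\eta'+d(\rho'\mu)$ extends to a closed form $\eta$ on $Z_n$ that equals $\xi$ on $V_{1/4}$.

*The symplectic form.* Fix $\varepsilon>0$ so small that $\omega_\varepsilon=\omega_0+\varepsilon\eta$ has positive square on the closure of $Z_n\setminus V_{1/2}$. Choose a nonnegative two-form $\beta$ on $p(V)$ that is supported in $p(V_{1/4})$ and positive on $p(V_{1/2})$. As in Thurston's construction [Th], set
$$\Omega=\omega_\varepsilon+t\,p^*\beta .$$
Since $\omega_0$ vanishes on the fibres, $\omega_0\wedge p^*\beta=0$. Therefore
$$\Omega^2=\omega_\varepsilon^2+2t\varepsilon\;\xi\wedge p^*\beta .$$
The first term is positive outside $V_{1/2}$. The second is nonnegative everywhere and positive on the compact set $V_{1/2}$. So $\Omega$ is symplectic for large $t$. On the fibres in $V_{1/2}$ it restricts to $\varepsilon\xi$. ∎

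### 3.5. Proof of Theorem A

Let $\phi$ be an area-preserving Dehn twist of $T^2$ that is the identity on a disc, and let $M_\phi$ be its mapping torus. The Kodaira–Thurston manifold $M_\phi\times S^1$ is a symplectic torus bundle over $T^2$ with $e=\sigma=0$ and $b_1=3$. A point of the fixed disc gives a symplectic section of square zero. Its exterior is a punctured-torus bundle over $T^2$, which is aspherical with $\pi_1$-injective boundary.

Sum $j$ copies of this manifold to $Z_n$, identifying their sections with $j$ distinct symplectic fibres of $V$. The result $Z_{n,j}$ is symplectic and has the same $e$ and $\sigma$ as $Z_n$. It is aspherical for the same reason as $Z_n$.

In each sum the meridians vanish in rational homology, since the tori are symplectic. Also $H_1$ of the section injects into $H_1(M_\phi\times S^1;\mathbb Q)$. By Mayer–Vietoris, each sum raises $b_1$ by $3-2=1$. Hence $b_1(Z_{n,j})=b_1(Z_n)+j$, and we keep those $j$ for which this number is odd.

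A complex surface homotopy equivalent to $Z_{n,j}$ would have $e=3n$ and $\sigma=\pm n$, hence $c_1^2>0$. It would then be projective [BHPV, IV.6], so its first Betti number would be even. This proves the first statement.

For the second statement, the pairs with $c<8\chi$ are covered by [ABBKP, AP]. Otherwise put $\sigma=c-8\chi\ge0$ and $\delta=9\chi-c\ge0$. The product of surfaces of genera $2$ and $\delta+1$ has signature $0$ and the required $\delta$, which settles the case $\sigma=0$.

This product contains a homologically essential Lagrangian torus. If $\sigma>0$, make that torus symplectic and sum it with a fibre in $Z_\sigma$. Both summands are aspherical, so the sum is minimal by (S2). It has the required invariants by (S1). ∎

## 4. Simply connected complex surfaces

Base change of a fibred ball quotient goes back to Sommese [So]. Rito and Roulleau [RR] use order-three quotients of unramified covers of the Cartwright–Steger surface. We allow the base change to ramify and require it to be surjective on fundamental groups. This makes the fundamental group of the quotient computable in every degree.

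### 4.1. The input

Let $X=\mathbb B^2/\Pi$ be the Cartwright–Steger surface. We use four known facts.

**(CS1)** $K_X^2=9$, $e(X)=3$ and $H_1(X;\mathbb Z)=\mathbb Z^2$. The Albanese map $\alpha:X\to E$ onto an elliptic curve has connected fibres, and a general fibre $F$ has genus $19$ [CS, CKY]. Thus $K_X\cdot F=36$.

**(CS2)** $X$ has an automorphism $\tau$ of order three. The induced automorphism of $E$, also written $\tau$, has three fixed points $p_0,p_1,p_2$. Over each lie exactly three fixed points of $X$. Those over $p_0$ have type $\frac13(1,1)$ and the others have type $\frac13(1,2)$ [CKY, Main Theorem].

**(CS3)** The fibres over $p_0,p_1,p_2$ are smooth, and the singular fibres of $\alpha$ have only nodes [Ri, KY].

**(CS4)** The minimal resolution $S_1$ of $Y=X/\tau$ is a simply connected minimal surface with $K^2=2$ and $p_g=1$. See [Ke], and also [Ri, §4] and [RR].

### 4.2. The construction

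Identify $E/\tau$ with $\mathbb P^1$, and write $p_i$ also for the image of $p_i$. Let $f:\mathbb P^1\to E/\tau$ be a holomorphic map of degree $d$. Call a point over some $p_i$ *special* if $f$ has local degree $1$ or $2$ there.

Let $C$ be the normalization of $\mathbb P^1\times_{E/\tau}E$. It carries an action of $\tau$ and an equivariant map $\psi:C\to E$ of degree $d$. Call $f$ *admissible* if the following hold.

- (i) $f$ is unramified over the images of the critical values of $\alpha$, and its local degrees over $p_0,p_1,p_2$ are at most $3$.
- (ii) There is a special point over each $p_i$. In particular, $C$ is connected.
- (iii) $\psi_*:\pi_1(C)\to\pi_1(E)$ is surjective.

A special point has *type I* if it has local degree $1$ over $p_0$, or local degree $2$ over $p_1$ or $p_2$. Otherwise it has *type II*. Let $a$ and $b$ be the numbers of points of types I and II, and put $k=a+b\ge3$.

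The triple cover $C\to\mathbb P^1$ is branched exactly at the special points. So $C$ has genus $k-2$, and the ramification divisor of $\psi$ has degree $2k-6$.

By (i), the surface $X_C=X\times_EC$ is smooth. Let $Y_f=X_C/\tau$ be its quotient by the diagonal action, and let $S_f$ be the minimal resolution of $Y_f$. Then $S_f$ fibres over $C/\tau=\mathbb P^1$ with general fibre $F$.

There are three fixed points of $X_C$ over each special point $q$. We determine their type. Suppose $\tau$ acts on $T_{p_i}E$ by the cube root of unity $\lambda$. By (CS2) and (CS3), it acts on the tangent line to the fibre at a fixed point by $\lambda$ if $i=0$, and by $\lambda^2$ otherwise. It acts on the tangent line to $C$ by $\lambda$ or $\lambda^2$ according as the local degree is $1$ or $2$. So the three singular points of $Y_f$ over $q$ have type $\frac13(1,1)$ if $q$ has type I, and type $\frac13(1,2)$ if $q$ has type II.

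The quotient of a genus $19$ curve by an order-three automorphism with three fixed points has genus $6$. Hence the fibre of $S_f$ over $q$ is
$$\begin{aligned}
&3D+R_1+R_2+R_3, && R_i^2=-3,\quad D^2=-1 &&\text{(type I)},\\
&3D+\textstyle\sum_{i=1}^3(2R_i+R_i'), && R_i^2=R_i'^2=-2,\quad D^2=-2 &&\text{(type II)}.
\end{aligned}\tag{4.1}$$
Here $D$ is smooth of genus $6$, the other components are smooth rational curves, and each $R_i$ meets $D$ transversely once.

**Proposition 4.1.** *If $f$ is admissible, then $S_f$ is a minimal surface of general type with*
$$\delta(S_f)=10a+12b-18,\qquad \sigma(S_f)=\frac{d-11a-16b}{3}. \tag{4.2}$$

*Proof.* Numerically, $K_{X_C}$ is the pullback of $K_X$ plus $2k-6$ fibres. The fibration $X_C\to C$ has $3d$ nodes. Therefore
$$K_{X_C}^2=9d+144(k-3),\qquad e(X_C)=3d+72(k-3).$$
Resolving a $\frac13(1,1)$ point lowers $K^2$ by $\frac13$. Resolving a $\frac13(1,2)$ point leaves it unchanged. Thus
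$$K_{S_f}^2=3d+48(k-3)-a>0,$$
$$e(S_f)=\frac{e(X_C)-3k}{3}+6a+9b=d+24(k-3)+5a+8b .$$
Now (4.2) follows from $\delta=(3e-K^2)/4$ and $\sigma=(K^2-2e)/3$.

It remains to show that $K_{S_f}$ is nef. It has nonnegative degree on fibre components, by (4.1) and the ampleness of $K_X$. Let $H$ be an irreducible curve not contained in a fibre. Write $\varphi:S_f\to Y$ for the natural map, and $R_q$ for the sum of the three $(-3)$-curves over a point $q$ of type I. Then
$$K_{S_f}\equiv\varphi^*K_Y+\frac{2k-6}{3}F-\frac13\sum_{q\text{ of type I}}R_q. \tag{4.3}$$

Type I points of local degree $2$ give ramification points of $\psi$, so there are at most $2k-6$ of them. Each satisfies $R_q\cdot H\le F\cdot H$. The second term of (4.3) therefore compensates for these points.

At a type I point of local degree $1$, a neighbourhood of the fibre maps isomorphically to a neighbourhood of the fibre of $S_1$ over $p_0$. The map from the normalization $\tilde H$ to $Y$ lifts to $S_1$. By (CS4), the class $K_{S_1}$ is nef, and it equals the pullback of $K_Y$ minus $\frac13R_{p_0}$. Hence
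$$\varphi^*K_Y\cdot H\ \ge\ \tfrac13\deg\bigl(R_{p_0}|_{\tilde H}\bigr)\ \ge\ \tfrac13\sum R_q\cdot H,$$
where the sum is over the type I points of local degree $1$. So $K_{S_f}\cdot H\ge0$. ∎

For $f=\mathrm{id}$ we have $(d,a,b)=(1,1,2)$. The formulas give $\chi=K^2=2$, in agreement with (CS4).

### 4.3. The fundamental group

**Proposition 4.2.** *If $f$ is admissible, then $\pi_1(S_f)$ is cyclic of order dividing $\gcd(d,36)$, and $\pi_1(F)\to\pi_1(S_f)$ is surjective.*

*Proof.* The exceptional sets are trees of spheres, so $\pi_1(S_f)=\pi_1(Y_f)$. Likewise $\pi_1(Y)=\pi_1(S_1)=1$.

Let $\Gamma$, $\Delta$ and $\Delta_f$ be the groups of all lifts of powers of $\tau$ to the universal covers $\mathbb B^2$, $\mathbb C$ and $\tilde C$ of $X$, $E$ and $C$. Lifts of $\alpha$ and $\psi$ induce homomorphisms
$$\Gamma\longrightarrow\Delta\longleftarrow\Delta_f .$$
Both are surjective, the second by (iii). By (CS1), the kernel of the first is $\Pi'=[\Pi,\Pi]$. Let $M$ be the kernel of the second, and put $\Gamma_f=\Gamma\times_\Delta\Delta_f$.

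*Step 1: the manifold $\mathbb B^2\times_{\mathbb C}\tilde C$ is connected and simply connected.*

Both $X\times_E\mathbb C=\mathbb B^2/\Pi'$ and $X\times_E\tilde C$ are Lefschetz fibrations over a plane. The fundamental group of each is $\pi_1(F)$ modulo the vanishing cycles along all paths from the base point to critical values.

Such a path in $E$ can be perturbed to avoid the branch values of $\psi$, and it then lifts to $C$. Conversely, such a path in $C$ projects to one in $E$. So the two sets of vanishing cycles coincide, and $X\times_E\tilde C\to\mathbb B^2/\Pi'$ is an isomorphism on $\pi_1$. Pulling back the universal cover $\mathbb B^2$ proves the claim.

The group $\Gamma_f$ acts properly discontinuously on $\mathbb B^2\times_{\mathbb C}\tilde C$ with quotient $Y_f$. By (S3),
$$Q:=\pi_1(Y_f)=\Gamma_f/\Theta,$$
where $\Theta$ is generated by the elements with fixed points.

*Step 2: $\Theta$ projects onto both $\Gamma$ and $\Delta_f$.*

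Call a nontrivial element *elliptic* if it has a fixed point. Elliptic elements of $\Gamma$ and $\Delta_f$ map to nontrivial rotations of $\mathbb C$. Suppose elliptic elements $\gamma\in\Gamma$ and $u\in\Delta_f$ map to the same rotation. Their fixed points both lie over its unique centre, so $(\gamma,u)\in\Theta$.

Every nontrivial rotation $r\in\Delta$ is the image of an elliptic element of each group. Indeed, its centre $z$ lies over some $p_i$. By (CS2) and (ii), both $X$ and $C$ have a $\tau$-fixed point over $p_i$. Since $\Pi$ and $\pi_1(C)$ surject onto $\pi_1(E)$, these points have lifts to $\mathbb B^2$ and $\tilde C$ that lie over $z$. The stabilizers of these lifts have order three and map onto the stabilizer of $z$, which contains $r$.

So the two projections of $\Theta$ contain all elliptic elements. By (S3), elliptic elements generate $\Gamma$ and $\Delta_f$, because $Y$ and $C/\tau$ are simply connected.

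*Step 3: $Q$ is abelian.*

By Step 2, the kernels $\Pi'\times1$ and $1\times M$ of the two projections both surject onto $Q$. These two subgroups commute with each other, so $Q$ is abelian. Since $\pi_1(F)$ surjects onto $\Pi'$, it also surjects onto $Q$.

*Step 4: the order of $Q$.*

The projection $\Gamma_f\to\Gamma$ is onto, so $[\Pi',\Pi]\times1$ lies in the commutator subgroup of $\Gamma_f$. Hence $Q$ is a quotient of $\Pi'/[\Pi',\Pi]$. Taking commutators gives a surjection
$$\mathbb Z\cong H_2(E)=\textstyle\bigwedge^2H_1(X)\longrightarrow\Pi'/[\Pi',\Pi].$$
Let $\kappa$ be the image of $[E]$. It generates $Q$.

Consider a map of degree $l$ from a closed connected oriented surface to $E$. Let $a_i,b_i$ be standard generators of the surface group, and let $A_i,B_i\in\Pi$ be any lifts of their images in $\pi_1(E)$. Then $\prod[A_i,B_i]$ represents $\kappa^l$.

First apply this to a surface in $X$ Poincaré dual to $K_X$. Its degree over $E$ is $36$. We may take $A_i,B_i$ to be the images of $a_i,b_i$ in $\Pi$, so $\kappa^{36}=1$.

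Next apply it to $\psi:C\to E$. In $\Gamma_f$ we have
$$\Bigl(\prod[A_i,B_i],\,1\Bigr)=\prod\bigl[(A_i,a_i),(B_i,b_i)\bigr].$$
So $\kappa^d$ is trivial in the abelian group $Q$. ∎

### 4.4. Admissible maps

**Lemma 4.3.** *Let $m\ge1$. There are admissible maps of degree $3m+2$ with $(a,b)=(4,0)$ and with $(a,b)=(1,3)$. There are admissible maps of degree $3m+1$ with $(a,b)=(3,1)$ and with $(a,b)=(0,4)$. Each has at least $m-1$ points of local degree $3$ over every $p_i$.*

*Proof.* For $d=3m+1$ or $3m+2$, define permutations of $\{1,\dots,d\}$ by
$$x=(1)(2\,3\,4)(5\,6\,7)\cdots,\qquad y=(1\,2)(3\,4\,5)(6\,7\,8)\cdots,$$
where the last cycle of each is cut off at $d$. They generate a transitive group.

Applying $x$ first, the product $xy$ has the cycles $(1\,2\,4)$ and $(3j,\,3j+2,\,3j+4)$ for $1\le j\le m-1$. Its one remaining cycle is $(3m,\,3m+2)$ if $d=3m+2$, and is the fixed point $3m$ if $d=3m+1$. The cycle types are:

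| $d$ | $x$ | $y$ | $xy$ |
|---|---|---|---|
| $3m+2$ | $3^m,1,1$ | $3^m,2$ | $3^m,2$ |
| $3m+1$ | $3^m,1$ | $3^{m-1},2,2$ | $3^m,1$ |

Each row has $d+2$ cycles in total. By the Riemann existence theorem and the Riemann–Hurwitz formula, $x$, $y$ and $(xy)^{-1}$ are the monodromies at $p_0,p_1,p_2$ of a map $f:\mathbb P^1\to\mathbb P^1$ with no other branch values. Conditions (i) and (ii) hold, and the two rows give $(a,b)=(4,0)$ and $(3,1)$.

For (iii), regard $\Delta$ and $\Delta_f$ as the orbifold fundamental groups of $E/\tau$ and $C/\tau$. The group $\Delta$ is generated by the loops $\bar x,\bar y$ about $p_0,p_1$, and these have order three. Sheet $1$ is fixed by $x$ and by $y^2$. So the image of $\Delta_f$ contains $\bar x$ and $\bar y^2$, and is therefore all of $\Delta$. Since $\pi_1(C)$ is the full preimage of $\pi_1(E)$ in $\Delta_f$, condition (iii) follows.

Exchanging the roles of $p_0$ and $p_1$ gives $(1,3)$ and $(0,4)$. ∎

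By (4.2), we obtain for every $m\ge1$ surfaces with the following invariants:
$$\begin{aligned}
d&=3m+2, & (a,b)&=(4,0), & \delta&=22, & \sigma&=m-14, & \chi&=m+8,\\
d&=3m+1, & (a,b)&=(3,1), & \delta&=24, & \sigma&=m-16, & \chi&=m+8.
\end{aligned}\tag{4.4}$$
The other two families in Lemma 4.3 have $\delta=28$ and $\delta=30$.

### 4.5. Proof of Theorem B

In (4.4), take $m$ odd in the first row and $m$ even in the second. Then $\gcd(d,36)=1$, so Propositions 4.1 and 4.2 give (1) and (2).

For (3), we modify the maps of Lemma 4.3. Write a 3-cycle of the monodromy at $p_i$ as a product of two transpositions. Move one or both of them to new simple branch values near $p_i$. The source remains connected, and it has genus zero because the total ramification is unchanged.

Conditions (i) and (ii) persist. So does (iii): the original loops $\bar x,\bar y$ now also enclose the new branch values, but their monodromies and their classes in $\Delta$ are unchanged.

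Moving one transposition adds $(1,1)$ to $(a,b)$. Moving both adds $(3,0)$ if $i=0$, and $(0,3)$ otherwise. These three moves raise $\delta$ by $22$, $30$ and $36$. They raise $11a+16b$ by $27$, $33$ and $48$.

Starting from $\delta\in\{22,24,28,30\}$, the possible values of $(\delta-22)/2$ form the set $\{0,1,3,4\}+\langle11,15,18\rangle$. The semigroup $\langle11,15,18\rangle$ contains $36,37,40,41,44,45$. So this set contains $36,\dots,46$, and hence every integer at least $36$. Thus every even $\delta\ge94$ arises.

Now let $(\chi,K^2)$ be as in (3). Then $\sigma\ge0$ and $\delta\ge94$, and the congruence says that $2\sigma+\delta\equiv0\pmod4$. In particular $\delta$ is even. Choose a starting family and $s$ moves leading to a pair $(a,b)$ with $10a+12b-18=\delta$. Put
$$d=3\sigma+11a+16b .$$
For the starting pairs $(4,0),(1,3),(3,1),(0,4)$, the number $11a+16b$ equals $44,59,49,64$. The moves do not change it modulo $3$. So $d$ has the residue modulo $3$ required by Lemma 4.3. Since $d\ge44+27s$, there are enough 3-cycles to make the moves in degree $d$.

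The resulting surface has the required $\sigma$ and $\delta$. Finally,
$$d\equiv\sigma+a\equiv\sigma+\delta/2+1\equiv1\pmod2 .$$
Hence $\gcd(d,36)=1$, and the surface is simply connected. ∎

## 5. Symplectic geography up to an additive constant

**Proposition 5.1.** *For all integers $\sigma\ge0$ and $\delta\ge28$ there is a simply connected minimal symplectic manifold $L$ with these invariants. It contains a symplectic torus $T$ of square zero whose complement is simply connected and contains a smooth sphere of square $-3$.*

The block used in the proof is a higher-genus, twisted version of the one in [APSY, §3].

*Proof.* *The block.* Fix $j\in\{1,2,3,4\}$ and $\nu\in\{1,2\}$. On a surface of genus $6-j\ge2$, choose a nonseparating curve $\ell$ in one handle. In another handle choose simple closed curves $\ell',\ell''$ that meet once. Let $\phi$ be an area-preserving Dehn twist supported near $\ell$.

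Put $W_0=M_\phi\times S^1$. This is an aspherical surface bundle over a torus with coordinates $(t,s)$. Give it the fibre area form plus $dt\wedge ds$. It has $e=\sigma=0$. The curve $\ell$ is null-homologous in $W_0$, since it lies in the image of $\phi_*-1$.

Choose distinct points $x_1,\dots,x_j$ outside $\ell'$ and the support of $\phi$, with $x_1\in\ell''$. Let $\Xi$ be the union of the fibre over a point $(t_0,s_0)$ and the sections $\{x_i\}\times T^2$. Smoothing its $j$ nodes gives a symplectic surface of genus $6$ and square $2j$. Blow up $r=2j-\nu$ points on this surface. We obtain $\Sigma\subset W$ with
$$\Sigma^2=\nu,\qquad \sigma(W)=-r,\qquad\delta(W)=r .$$
The map $\pi_1(\Sigma)\to\pi_1(W)$ is onto, and $\ell$ is a nonseparating curve on $\Sigma$.

For $t_1\ne t_0$, the torus $T=\ell'\times\{t_1\}\times S^1_s$ is Lagrangian and disjoint from $\Xi$. We perform the smoothings and blow-ups in small balls disjoint from $T$.

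In $W_0$, the torus $\ell''\times S^1_t\times\{s_0\}$ meets $T$ transversely once. Its two coordinate circles through $(x_1,t_0,s_0)$ lie in $\Xi$. Consequently:

$(*)$ In $\pi_1(W\setminus T)$, a meridian of $T$ is conjugate to a commutator of two elements in the image of $\pi_1(\Sigma)$.

*The sum.* Let $S$ be a surface from (4.4), with no parity condition on $m$. Let $D\subset S$ be a genus $6$ curve from (4.1) with $D^2=-\nu$. The available pairs $(\delta(S),\nu)$ are $(22,1)$, $(24,2)$ and $(24,1)$.

A neighbourhood of the fibre containing $D$ has fundamental group $\pi_1(D)$ and contains a general fibre. By Proposition 4.2, $\pi_1(D)$ therefore surjects onto the cyclic group $\pi_1(S)$. Some primitive class in $H_1(D)$ maps to a generator. Represent it by a nonseparating simple closed curve, and identify $D$ with $\Sigma$ so that this curve goes to $\ell$. Put
$$L=S\#_{D=\Sigma}W .$$

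*The fundamental group.* The sphere $R_1$ meets $D$ once, so the meridian of $D$ is trivial in $\pi_1(S\setminus D)$. By van Kampen's theorem, $\pi_1(L)$ is the pushout of
$$\pi_1(S)\longleftarrow\pi_1(\Sigma)\longrightarrow\pi_1(W).$$
Both maps are onto. So $\pi_1(L)$ is cyclic and generated by $\ell$. Since $\ell$ is null-homologous in $W$, we get $\pi_1(L)=1$.

The same pushout with $W\setminus T$ in place of $W$ computes $\pi_1(L\setminus T)$. The image of $\pi_1(\Sigma)$ in it factors through $\pi_1(S)$, so it is abelian. By $(*)$, the meridian of $T$ is trivial. Hence $\pi_1(L\setminus T)=\pi_1(L)=1$.

It follows that $[T]$ is primitive, so we may make $T$ symplectic by (S1). The surface $S$ has at least three fibres of type I. One that does not contain $D$ supplies the $(-3)$-sphere.

*Minimality.* The surface $S$ is minimal. Since $W_0$ is aspherical, every $(-1)$-sphere in $W$ represents an exceptional class up to sign, and so meets $\Sigma$. Neither summand is an $S^2$-bundle. Thus $L$ is minimal by (S2).

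*The invariants.* We have $\delta(L)=\delta(S)+5+2j-\nu$. As $j$ runs from $1$ to $4$, this gives:

| $(\delta(S),\nu)$ | $\delta(L)$ |
|---|---|
| $(22,1)$ | $28,30,32,34$ |
| $(24,2)$ | $29,31,33,35$ |
| $(24,1)$ | $30,32,34,36$ |

In each case $\sigma(L)=\sigma(S)-r$ takes every nonnegative value as $m$ varies. This proves the proposition for $28\le\delta\le36$.

*Larger $\delta$.* Let $B$ be a square-zero torus in a four-manifold $M$, which need not be closed. Since $L\setminus T$ is simply connected, van Kampen's theorem gives
$$\pi_1(L\#_{T=B}M)=\pi_1(M)/\langle\!\langle\pi_1(B)\rangle\!\rangle. \tag{5.1}$$

Sum $L$ with $E(n)$ along a fibre. This raises $\delta$ by $9n$ and lowers $\sigma$ by $8n$. The sum is minimal by (S2), because $E(n)$ is minimal for $n\ge2$ and every exceptional sphere in $E(1)$ meets the fibre.

The complement of a regular fibre in $E(n)$ is simply connected. So by (5.1), a second fibre serves as the new torus $T$. Since the initial signature was an arbitrary nonnegative integer, we obtain all $\sigma\ge0$ and $\delta\ge28$. ∎

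### Proof of Theorem C

Take $(L,T)$ from Proposition 5.1 with $\sigma=c-8\chi$ and $\delta=9\chi-c$.

(1) For each $i\ge0$, Burde's theorem [Bu] gives a fibred knot with Alexander polynomial
$$\Delta_i(t)=t^2-1+t^{-2}+i\,(t-2+t^{-1}).$$
Let $L_i$ be the result of Fintushel–Stern knot surgery along $T$ with this knot. It is a symplectic sum of $L$ with an aspherical surface bundle over $T^2$, so it is minimal.

The manifold $L_i$ is simply connected by (5.1) and has the same $e$ and $\sigma$ as $L$. Its intersection form is odd, because it contains the $(-3)$-sphere, and it is indefinite. Freedman's theorem [Fr] gives the stated homeomorphism type.

Since $b^+(L)=2\chi-1>1$, Taubes's theorem [Ta] gives $SW_L\ne0$ in the integral domain $\mathbb Z[H_2(L)]$. The knot surgery formula [FS1; FS2, Lecture 3] states that
$$SW_{L_i}=SW_L\cdot\Delta_i(t^2),$$
where $t$ corresponds to $[T]$. The right side has the form $P+iP'$ with $P'\ne0$. So the largest absolute value of a Seiberg–Witten invariant of $L_i$ tends to infinity with $i$. Infinitely many of the $L_i$ are therefore pairwise nondiffeomorphic.

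(2) We use the block of [APSY, Lemma 4.1]. Let $\phi$ be an area-preserving diffeomorphism of $T^2$ that fixes a disc pointwise and induces
$$\begin{pmatrix}m+2&-1\\1&0\end{pmatrix}$$
on homology. The aspherical symplectic manifold $M_\phi\times S^1$ has $e=\sigma=0$ and a symplectic section $B$ of square zero. Its sum with $L$ is minimal and has the same invariants as $L$. By (5.1), the fundamental group of the sum is $\operatorname{coker}(\phi_*-1)\cong\mathbb Z/m$.

(3) Gompf [Go, §4] realizes $G$ as the fundamental group of a symplectic manifold $M_G$. It is obtained by summing copies of $E(1)$, along their fibres, to a product of a torus and a surface of positive genus. It is minimal by (S2). A further fibre $B$ of one of the elliptic summands is a symplectic torus of square zero with trivial image in $\pi_1(M_G)$.

The sum $L\#_{T=B}M_G$ is minimal, and its fundamental group is $G$ by (5.1). Since $\sigma(M_G)\le0$, letting $L$ vary realizes every $\sigma\ge0$ and every $\delta\ge C_G:=28+\delta(M_G)$. ∎

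## References

[ABBKP] A. Akhmedov, S. Baldridge, R. İ. Baykur, P. Kirk, B. D. Park, *Simply connected minimal symplectic 4-manifolds with signature less than −1*, J. Eur. Math. Soc. 12 (2010).

[AHP] A. Akhmedov, M. C. Hughes, B. D. Park, *Geography of simply connected nonspin symplectic 4-manifolds with positive signature*, Pacific J. Math. 261 (2013).

[AP] A. Akhmedov, B. D. Park, *Exotic smooth structures on small 4-manifolds with odd signatures*, Invent. Math. 181 (2010).

[APSY] A. Akhmedov, B. D. Park, S. Sakallı, S.-K. Yeung, *Finite cyclic fundamental groups and exotic universal covers from the Cartwright–Steger surface*, arXiv:2610.23711.

[AS] A. Akhmedov, S. Sakallı, *On the geography of simply connected nonspin symplectic 4-manifolds with nonnegative signature*, Topology Appl. 206 (2016).

[ASY] A. Akhmedov, S. Sakallı, S.-K. Yeung, *Complex ball quotients and new symplectic 4-manifolds with nonnegative signatures*, Taiwanese J. Math. 28 (2024).

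[Ar] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968).

[Ba] R. İ. Baykur, *Small exotic 4-manifolds with signature zero*, arXiv:2611.39081.

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[BK] S. Baldridge, P. Kirk, *Symplectic 4-manifolds with arbitrary fundamental group near the Bogomolov–Miyaoka–Yau line*, J. Symplectic Geom. 4 (2006).

[BSS] R. İ. Baykur, A. I. Stipsicz, Z. Szabó, *Small Lefschetz fibrations on the BMY line*, arXiv:2610.02261.

[Bu] G. Burde, *Alexanderpolynome Neuwirthscher Knoten*, Topology 5 (1966).

[CKY] D. I. Cartwright, V. Koziarz, S.-K. Yeung, *On the Cartwright–Steger surface*, J. Algebraic Geom. 26 (2017).

[CS] D. I. Cartwright, T. Steger, *Enumeration of the 50 fake projective planes*, C. R. Math. Acad. Sci. Paris 348 (2010).

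[FHP] S. Fushida-Hardy, R. Harris, B. D. Park, *Slope inequalities for the geography problem of spin symplectic 4-manifolds*, arXiv:2608.25889.

[Fr] M. H. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[FS1] R. Fintushel, R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

[FS2] R. Fintushel, R. Stern, *Six lectures on four 4-manifolds*, IAS/Park City Math. Ser. 15, AMS, 2009.

[Go] R. E. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[GS] R. E. Gompf, A. I. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.

[Hi] F. Hirzebruch, *Chern numbers of algebraic surfaces: an example*, Math. Ann. 266 (1984).

[Ho] R.-P. Holzapfel, *Chern numbers of algebraic surfaces: Hirzebruch's examples are Picard modular surfaces*, Math. Nachr. 126 (1986).

[Ke] J. Keum, *The bicanonical map of the Cartwright–Steger surface*, arXiv:1801.00733.

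[KY] V. Koziarz, S.-K. Yeung, *Stability of the Albanese fibration on the Cartwright–Steger surface*, arXiv:2001.02141.

[Li1] T.-J. Li, *Smoothly embedded spheres in symplectic 4-manifolds*, Proc. Amer. Math. Soc. 127 (1999).

[Li2] T.-J. Li, *Kodaira dimension in low dimensional topology*, arXiv:1511.04831.

[Ni] M. Niepel, *Examples of symplectic 4-manifolds with positive signature*, arXiv:math/0601690.

[Ri] C. Rito, *Surfaces with canonical map of maximum degree*, arXiv:1903.03017.

[RR] C. Rito, X. Roulleau, *On a sequence of singular ball quotient surfaces on the line $K^2=9\chi-18$*, arXiv:2510.09588.

[RU] X. Roulleau, G. Urzúa, *Chern slopes of simply connected complex surfaces of general type are dense in [2,3]*, Ann. of Math. 182 (2015).

[So] A. J. Sommese, *On the density of ratios of Chern numbers of algebraic surfaces*, Math. Ann. 268 (1984).

[St] A. I. Stipsicz, *Simply connected 4-manifolds near the Bogomolov–Miyaoka–Yau line*, Math. Res. Lett. 5 (1998).

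[Ta] C. H. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994).

[Th] W. P. Thurston, *Some simple examples of symplectic manifolds*, Proc. Amer. Math. Soc. 55 (1976).

[Us] M. Usher, *Minimality and symplectic sums*, Int. Math. Res. Not. (2006), Art. ID 49857.
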